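\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vy}{\mathbf y}
\newcommand{\vz}{\mathbf z}
\newcommand{\vf}{\mathbf f}
\newcommand{\vg}{\mathbf g}
\newcommand{\vm}{\mathbf m}
\newcommand{\vn}{\mathbf n}
\newcommand{\vB}{\mathbf B}
\newcommand{\vC}{\mathbf C}
\newcommand{\vU}{\mathbf U}
\newcommand{\vW}{\mathbf W}
\newcommand{\vY}{\mathbf Y}
\newcommand{\vZ}{\mathbf Z}
\newcommand{\vp}{\boldsymbol\varphi}
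\newcommand{\Div}{\operatorname{div}}
\newcommand{\Curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lam}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\Dt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Statistical negligibility of singular times for compressible magnetohydrodynamics with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider finite energy weak solutions of the viscous, resistive, compressible magnetohydrodynamic system in a smooth container with no-slip walls. Let the adiabatic exponent satisfy $\gamma>1$ in two dimensions or $\gamma>3$ in three. We prove that every such solution is regular outside a closed set of times of Hausdorff dimension less than one. Near a regular time the density is bounded away from the walls, the velocity gradient and the pressure are bounded in $L^2$ up to the walls, and the energy equality holds. Large data, vacuum and all physically admissible viscosities are allowed. For random data, each time outside a deterministic set of dimension less than one is almost surely regular, both before and after the first blow-up. The walls are handled by an $L^3$ inequality for the harmonic Bergman projection.
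\end{abstract}

\section{Introduction}

Viscosity does not prevent a smooth compressible flow from imploding. This was shown for the isentropic Navier--Stokes system by Merle et al.~\cite{MRRS}, Buckmaster et al.~\cite{BCG} and Cao-Labora et al.~\cite{CGSS}. Weak solutions survive such an event. Their global existence is due to Lions \cite{Lions} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}; see Hu and Wang \cite{HW} for magnetohydrodynamics (MHD) and \cite{HPZ,LZ} for recent progress on small adiabatic exponents. They are also the limits of numerical schemes when no smooth solution is available \cite{DM,FLSY2,Karper}. Very little is known about their regularity after the first singularity.

Feireisl, Luk\'a\v cov\'a-Medvi\v dov\'a, She and Yuan \cite{FLSY} put forward the hypothesis that singularities are statistically negligible. They analyzed a Monte Carlo finite volume method for compressible MHD in a slab with no-slip walls. In their results a sample is either stopped when its amplitude first reaches a given level, or discarded for good when it blows up. Our aim is to prove a form of their hypothesis that remains valid afterwards: at any prescribed time outside a thin deterministic set, a random weak solution is almost surely regular.

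For incompressible fluids the corresponding deterministic fact is the structure theorem of Leray \cite{Leray}; see Scheffer \cite{Sch} for the dimension of the singular times and Sermange and Temam \cite{ST} for MHD. For compressible fluids, bounds on $\norm{\nabla\vu(t)}_{L^2}$ are known for specially constructed solutions, either with small energy (Hoff \cite{Hoff}) or for a short time (Desjardins \cite{Des}, Haspot \cite{Has}). Small solutions near a flat no-slip wall were constructed by Perepelitsa \cite{Per} and by Wang and Zhong \cite{WZ}; the latter work, like ours, controls the pressure in integral norms. We have not found a counterpart of Leray's theorem for the compressible no-slip problem in the literature.

Three obstacles have to be overcome.
\begin{itemize}
\item Leray restarts a strong solution at almost every time and invokes weak--strong uniqueness. Here the density at such a time merely belongs to a Lebesgue space, and it may vanish.
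\item The pressure of a weak solution is not known to be square integrable.
\item The effective viscous flux satisfies no boundary condition at a no-slip wall. The expansion of compressed gas is opposed there by a harmonic function of the same order as the pressure. This effect is not small, however small the energy may be.
\end{itemize}

\subsection{Compressible MHD system}

Let $Q\subset\T^2\times\R$ be a bounded domain of class $C^\infty$. The periods are arbitrary, so this includes all smooth bounded domains of $\R^3$ as well as the slab $\T^2\times(-1,1)$ of \cite{FLSY}. The density $\vr$, the velocity $\vu$ and the magnetic field $\vB$ satisfy
\begin{subequations}\label{pde}
\begin{gather}
\partial_t\vr+\Div(\vr\vu)=0,\label{p1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p=\Lam\vu+\Curl\vB\times\vB+\vr\vg,\label{p2}\\
\partial_t\vB=\Curl(\vu\times\vB-\zeta\Curl\vB),\qquad\Div\vB=0\label{p3}
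\end{gather}
\end{subequations}
in $(0,T)\times Q$. Here $\vg$ is bounded, $\zeta>0$, and
\[
p=a\vr^\gamma+b\vr,\quad a>0,\ b\ge0,\qquad
\Lam=\mu\Delta+(\mu+\lambda)\nabla\Div,\quad\mu>0,\ \lambda+\tfrac23\mu\ge0 .
\]
We write $\vm=\vr\vu$ and $\nu=2\mu+\lambda$. The boundary conditions are
\begin{equation}\label{bc}
\vu|_{\partial Q}=0,\qquad\vn\times(\vB-\vB_B)|_{\partial Q}=0,
\end{equation}
where $\vB_B\in C^\infty(\overline Q;\R^3)$ is solenoidal and harmonic, like the linear profile used in \cite{FLSY}. We set $d=2$ if the domain, the data and the solution are invariant under translations in $x_2$, and $d=3$ otherwise. Throughout the paper,
\begin{equation}\label{range}
d=2,\ \gamma>1\qquad\text{or}\qquad d=3,\ \gamma>3 .
\end{equation}

\subsection{Strategy and main results}

The argument has four parts. We first show that a high pressure makes the gas expand, in an integral sense, even next to a wall. Next, at a time where the dissipation is not concentrated, we show that large values of the pressure carry little energy. We then propagate this information by a Moreau--Yosida regularization (cf.~\cite{Bre}) of Hoff's functional, which can be differentiated along an arbitrary weak solution. No uniqueness theorem is needed. Finally, we bound the density in the interior.

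Several ingredients are borrowed. The relative energy is taken from \cite{FJN} and the pressure test from \cite{FNP,Lions}. Subtracting from $\vu$ its elliptic response to the pressure is a device of \cite{Has,SWZ}; it is combined with the relative energy in the uniqueness proof of \cite{PV}. The interior density bound adapts the commutator argument of \cite{Des,Lions}.

\begin{itemize}
\item Our first result is Theorem \ref{T1}. For every finite energy weak solution, the set $\Sigma$ of singular times is closed in $(0,T)$ and
\[
\dim_H\Sigma\le\frac1\gamma\quad(d=2),\qquad\mathcal H^{\frac23+\frac1\gamma}(\Sigma)=0\quad(d=3).
\]
Near any other time, $\nabla\vu$ and $p$ are bounded in $L^2(Q)$, $\vB$ is bounded, $\vr$ is bounded on compact subsets of $Q$, and the energy equality holds. The choice $\vB\equiv0$ covers the weak solutions of \cite{FNP}.

\item Our second result is Theorem \ref{T2}. For a random weak solution there is a deterministic set $\Sigma_0$, obeying the same bound on the dimension, such that
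\[
\mathbb P[\,t\text{ is a singular time}\,]=0\qquad\text{for every }t\in(0,T)\setminus\Sigma_0 .
\]
Moreover, Monte Carlo averages that ignore states of amplitude above $M$ converge, as $M\to\infty$ and the sample size grows, to the full expected value on all of $(0,T)$.
\end{itemize}

\begin{Remark}
We do not prove that almost every sample avoids blow-up altogether. Nor do we prove uniqueness after blow-up, convergence of a particular scheme, or boundedness of the density at the wall. The value $\gamma=5/3$ is covered for $d=2$, the setting of the computations in \cite{FLSY}, but not for $d=3$. The threshold $\gamma=3$ is dictated by scaling. The isentropic Navier--Stokes system is invariant under $t\sim\tau$, $\vr\sim\tau^{-1/\gamma}$, $x\sim\tau^{(\gamma+1)/(2\gamma)}$, and $\norm{\nabla\vu}_{L^2}$ is subcritical exactly in the range \eqref{range}.
\end{Remark}

The paper is arranged as follows. Section \ref{W} introduces weak solutions and the relative energy. The inequality at the wall is proved in Section \ref{B}, the bound on large pressures in Section \ref{C}, and the stability estimate in Section \ref{Y}. Section \ref{D} contains the deterministic result and Section \ref{R} its statistical consequences.

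\section{Weak solutions to the compressible MHD system}\label{W}

\subsection{Finite energy weak solutions}

Let $\mathcal V=\{\vC\in W^{1,2}(Q;\R^3):\vn\times\vC|_{\partial Q}=0\}$ and $\mathcal P(\vr)=\frac a{\gamma-1}\vr^\gamma+b\vr\log\vr$. Integrals without a domain are taken over $Q$, and $\norm\cdot_r$ is the norm of $L^r(Q)$. We set
\[
\fa(\vu,\vv)=\int\big(\mu\nabla\vu:\nabla\vv+(\mu+\lambda)\Div\vu\,\Div\vv\big),\qquad
E=\int\Big(\tfrac12\vr|\vu|^2+\mathcal P(\vr)+\tfrac12|\vB-\vB_B|^2\Big).
\]

\begin{Definition}[{\bf Weak solution}]
A triple $(\vr,\vu,\vB)$ is a finite energy weak solution of \eqref{pde}, \eqref{bc} if the following holds.
\begin{itemize}
\item $\vr\ge0$, $E\in L^\infty(0,T)$, $\vu\in L^2(0,T;W^{1,2}_0)$, $\vB-\vB_B\in L^2(0,T;\mathcal V)$ and $\Div\vB=0$.
\item With $\vr,\vu$ extended by zero, the equation
\begin{equation}\label{ren}
\partial_t\beta(\vr)+\Div(\beta(\vr)\vu)=\big(\beta(\vr)-\vr\beta'(\vr)\big)\Div\vu
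\end{equation}
holds in $\mathcal D'((0,T)\times\T^2\times\R)$ for $\beta(\vr)=\vr$, and for each $\beta\in C^1[0,\infty)$ that vanishes at $0$ and is constant for large $\vr$.
\item Equation \eqref{p2} holds in $\mathcal D'((0,T)\times Q)$, and $\Dt\int\vB\cdot\vC=\int(\vu\times\vB-\zeta\Curl\vB)\cdot\Curl\vC$ for all $\vC\in\mathcal V$.
\item There is a Radon measure $\fd\ge0$ on $(0,T)$ such that, in $\mathcal D'(0,T)$,
\begin{equation}\label{en}
\Dt E+\fa(\vu,\vu)+\zeta\norm{\Curl\vB}_2^2+\fd=\int\vr\vg\cdot\vu-\int(\vu\times\vB-\zeta\Curl\vB)\cdot\Curl\vB_B .
\end{equation}
\end{itemize}
\end{Definition}

Relation \eqref{en} is the energy inequality in the differential form of \cite{FNP,HW}. By dominated convergence, \eqref{ren} extends to continuous, piecewise $C^1$ functions $\beta$. Put
\[
D(t)=\norm{\nabla\vu(t)}_2^2+\norm{\vB(t)}_{W^{1,2}}^2
\]
and fix $L$ such that
\begin{equation}\label{L}
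\begin{gathered}
L^{-1}\le\mu,\zeta\le L,\qquad|\lambda|+\norm\vg_{L^\infty}+\norm{\vB_B}_{C^2}\le L,\\
\operatorname*{ess\,sup}_{(0,T)}\int\big(\vr|\vu|^2+\vr^\gamma+|\vB|^2\big)+\int_0^TD\dt\le L .
\end{gathered}
\end{equation}
The initial data enter our results only through $L$.

\subsection{Notations}

\paragraph{Exponents and constants.}
If $d=3$ we set $n=3$. If $d=2$ we fix a real number $n\in(2,3)$ with $n<4\gamma/(\gamma+1)$, and take all functions independent of $x_2$, except in the proofs of Lemma \ref{Lhalf} and Proposition \ref{Pwall}. In both cases the Sobolev embeddings hold with $n$ in the role of the dimension. In particular $W^{1,2}\subset L^{2^*}$, where $2^*=\frac{2n}{n-2}\ge6$, and
\begin{equation}\label{GN}
\norm f_r\lesssim\norm f_2^{1-t}\norm f_{W^{1,2}}^t,\qquad t=\tfrac n2-\tfrac nr\in[0,1].
\end{equation}
We define
\[
\theta=\frac n2\Big(1+\frac1\gamma\Big)-1,\qquad\sigma=1-\frac2n(1-\theta)=2-\frac4n+\frac1\gamma .
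\]
By \eqref{range},
\begin{equation}\label{exp}
1+\tfrac1\gamma<\tfrac4n,\qquad\gamma>\tfrac n2,\qquad\tfrac n2-1<\theta<\sigma<1 .
\end{equation}
The positive constants $c$, and those implicit in $\lesssim$ and $\approx$, depend only on $Q$, $p$, $n$, $L$ and the exponents displayed, unless stated otherwise.

\paragraph{Lam\'e operator and Maxwell stress.}
By $\Lam^{-1}$ we denote the inverse of $\Lam$ with zero Dirichlet data. For $1<r<\infty$,
\begin{equation}\label{ell}
\norm{\nabla\Lam^{-1}\Div\mathbb F}_r\lesssim\norm{\mathbb F}_r,\qquad\norm{\Lam^{-1}\vf}_{W^{2,r}}\lesssim\norm\vf_r ,
\end{equation}
and the first estimate also holds in a half-space \cite{ADN,GM}. With $\mathbb M(\vB)=\vB\otimes\vB-\frac12|\vB|^2\mathbb I$ we have $\Curl\vB\times\vB=\Div\mathbb M(\vB)$ for solenoidal $\vB$. Hence
\begin{equation}\label{max}
\int(\vv\times\vB)\cdot\Curl\vB=\int\mathbb M(\vB):\nabla\vv,\qquad\vv\in W^{1,2}_0 .
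\end{equation}

\paragraph{Lipschitz truncation.}
For $\vf\in W_0^{1,2}$ and $K>0$ there is $\vf_K\in W^{1,\infty}_0$ with $|\nabla\vf_K|\le K$ and
\begin{equation}\label{lip}
K^2|\{\vf\ne\vf_K\}|+\norm{\nabla(\vf-\vf_K)}_2^2\lesssim\int_{\{|\nabla\vf|>cK\}}|\nabla\vf|^2\dx ,
\end{equation}
see \cite{AF}. Indeed, on the set where the maximal function of $\nabla\vf$ is at most $2cK$, the field $\vf$ has Lipschitz constant $\lesssim cK$ and $|\vf|\lesssim cK\dist(\cdot,\partial Q)$. One extends $\vf$ from this set and uses the weak type inequality.

\paragraph{One-sided convolutions.}
Choose a finite smooth partition of unity $(\phi_j)$ on $\overline Q$ and non-negative mollifiers $\xi_j$, supported in small balls away from the origin, with the following property: $x+ty\in Q$ whenever $x\in\overline Q\cap\operatorname{supp}\phi_j$, $y\in\operatorname{supp}\xi_j$ and $0<t\le1$. The kernel $\Gamma_j(x)=x\int_1^\infty\xi_j(sx)s^2\,{\rm d}s$, of Bogovskii's type \cite{Bog}, is compactly supported and homogeneous of degree $-2$ near $0$. It satisfies $\Div\Gamma_j=\delta_0-\xi_j$. For $0<\ell\le1$ and $f$ extended by zero, let
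\[
\mathcal M_\ell f=\sum_j\ell^{-3}\xi_j(\cdot/\ell)*(\phi_jf),\qquad
\mathcal B_\ell f=\sum_j\ell^{-2}\Gamma_j(\cdot/\ell)*(\phi_jf).
\]
Then $\mathcal M_\ell f\in C_c^\infty(Q)$, $\mathcal B_\ell f$ vanishes outside $Q$, and $\Div\mathcal B_\ell f=f-\mathcal M_\ell f$. The inequalities of Young and Calder\'on--Zygmund give
\begin{equation}\label{conv}
\begin{gathered}
\norm{\mathcal M_\ell f}_s\lesssim\ell^{\frac ns-\frac nr}\norm f_r,\qquad\norm{\mathcal B_\ell f}_r\lesssim\ell\norm f_r\qquad(1\le r\le s\le\infty),\\
\norm{\nabla\mathcal B_\ell f}_r\lesssim\norm f_r,\qquad\norm{\mathcal B_\ell\Div\vf}_r\lesssim\norm\vf_r\qquad(1<r<\infty).
\end{gathered}
\end{equation}
In the last estimate, $\Div\vf$ is the divergence of the zero extension.

\subsection{Relative energy}

Let $q=q(\vr)$ be continuous, piecewise $C^1$ and constant for large $\vr$, with $0\le q\le p$ and $p-q=O(\vr^2)$ near $0$. We set
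\[
\mathcal P_q(\vr)=\vr\int_0^\vr\frac{(p-q)(s)}{s^2}\,{\rm d}s,\qquad
\mathcal R=\int\Big(\tfrac12\vr|\vu-\vv|^2+\mathcal P_q(\vr)+\tfrac12|\vB-\vC|^2\Big).
\]
A field $\vv$ is called \emph{admissible} if $\vv\in L^\infty(0,T;W_0^{1,r})$ for all $r<\infty$, $\Div\vv$ is bounded, and $\partial_t\vv\in L^2(0,T;L^{2^*})$.

\begin{Lemma}[{\bf Relative energy balance}]\label{Lrel}
Let $\vv$ be admissible, $\vC-\vB_B\in L^\infty(0,T;\mathcal V)$ and $\partial_t\vC\in L^2((0,T)\times Q)$. Then $\vv$ may be used as a test function in \eqref{p2}, and
\begin{align}
\Dt\mathcal R+\fd={}&\int\vr(\vv-\vu)\cdot(\partial_t\vv+\vu\cdot\nabla\vv-\vg)+\fa(\vu,\vv-\vu)\nonumber\\
&-\int(p-q)\Div\vv-\int q\Div(\vv-\vu)\nonumber\\
&+\int(\vC-\vB)\cdot\partial_t\vC+\zeta\int\Curl\vB\cdot\Curl(\vC-\vB)\nonumber\\
&+\int(\vv\times\vB)\cdot\Curl\vB-\int(\vu\times\vB)\cdot\Curl\vC .\label{rel}
\end{align}
The integrated form holds between any two times outside a null set. The same null set serves if time independent elements of $W^{1,\infty}_0$ and $\mathcal V$ are added to $\vv$ and $\vC$.
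\end{Lemma}

\begin{proof}
As $\gamma>n/2$, we have $\vm\in L^2(0,T;L^{(2^*)'})$ and $\vr|\vu|^2\in L^1(0,T;L^r)$ for some $r>1$. The divergences of $\mathcal M_\ell\vv$ are uniformly bounded and converge in measure as $\ell\to0$, which is enough for $p\in L^1$. After a further mollification in time we may therefore test \eqref{p2} by $\vv$, \eqref{p1} by $|\vv|^2/2$ and \eqref{p3} by $\vC-\vB_B$.

The function $F=\mathcal P-\mathcal P_q$ is affine for large $\vr$ and satisfies $\vr F'-F=q$. Hence \eqref{ren}, after an approximation near $\vr=0$, gives $\Dt\int F(\vr)=-\int q\Div\vu$. Combining these four identities with \eqref{en} yields \eqref{rel}.

Finally, $\mathcal V$ and the balls of $W^{1,\infty}_0$ are separable in the $W^{1,2}$ norm, and both sides of the integrated identity are continuous on them. This proves the last assertion.
\end{proof}

\section{Response of the velocity to the pressure}\label{B}

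For a scalar function $q$ let
\[
\vZ[q]=\Lam^{-1}\nabla q,\qquad\mathsf Hq=q-\nu\Div\vZ[q].
\]
Thus $\fa(\vZ[q],\vp)=\int q\Div\vp$ for $\vp\in W_0^{1,2}$. Consequently $\mathsf H$ is self-adjoint on $L^2$. It is bounded on $L^r$ for $1<r<\infty$, and $\mathsf Hq$ is harmonic because $\Div\Lam=\nu\Delta\Div$. Without walls $\mathsf Hq$ would be a constant.

\subsection{The half-space}

\begin{Lemma}\label{Lhalf}
In the half-space $\R^3_+=\{x_3>0\}$ we have
\[
\int_{\R^3_+}q^2\,\mathsf Hq\dx\le\frac34\int_{\R^3_+}q^3\dx
\]
for every bounded, compactly supported $q\ge0$.
\end{Lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $L^2(\R^3_+)$ onto the harmonic functions. We first recall that $\mathsf H$ is a multiple of $\Pi$, a fact known from the theory of the Cosserat spectrum \cite{Mik}. Since $\mathsf H$ is self-adjoint with harmonic range, $\mathsf H=\mathsf H\Pi$. The functions $\varphi=\partial_3\chi$, with $\chi$ harmonic and rapidly decreasing, are dense in the range of $\Pi$. The field $x_3\nabla\chi$ vanishes on the boundary, and
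\[
\Div(x_3\nabla\chi)=\varphi,\qquad\Lam(x_3\nabla\chi)=(3\mu+\lambda)\nabla\varphi .
\]
Therefore
\[
\mathsf H=\frac{\mu}{3\mu+\lambda}\,\Pi,\qquad0<\frac\mu{3\mu+\lambda}\le\frac37 .
\]
It remains to prove that $\int_{\R^3_+}q^2\,\Pi q\dx\le\frac74\int_{\R^3_+}q^3\dx$.

After a Fourier transform in $x'=(x_1,x_2)$, the kernel of $\Pi$ is $2|\xi|e^{-|\xi|(x_3+y_3)}$. Thus, cf.\ \cite[Chapter 8]{ABR},
\[
\Pi(x,y)=\frac1\pi\,\frac{2s^2-r^2}{(s^2+r^2)^{5/2}},\qquad s=x_3+y_3,\quad r=|x'-y'| .
\]
Its positive part $\Pi^+$ satisfies
\[
\int_{\R^2}\Pi^+(x,y)\,{\rm d}y'=\Big[\frac{2r^2}{(s^2+r^2)^{3/2}}\Big]_{r=0}^{r=\sqrt2s}=\frac4{3\sqrt3}\,\frac1{x_3+y_3},
\]
and the negative part has the same integral. By Hilbert's inequality, the kernel $(x_3+y_3)^{-1}$ has norm $\pi/\sin(\pi/k)$ on $L^k(0,\infty)$. So the integrals below converge absolutely, and $\Pi^+$ has norm at most $8\pi/(3\sqrt3)$ on $L^6(\R^3_+)$.

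Write $q_x=q(x)$. By the symmetry of the kernel,
\[
\int_{\R^3_+}q^2\,\Pi q\dx=\int_{\R^3_+}q^{3/2}\,\Pi q^{3/2}\dx+\frac12\iint\Pi(x,y)\,q_xq_y\big(\sqrt{q_x}-\sqrt{q_y}\big)^2\dx\,{\rm d}y .
\]
The first term is at most $\int_{\R^3_+}q^3\dx$. Since $t(1-t)^2\le\frac4{27}$ on $[0,1]$,
\[
0\le q_xq_y\big(\sqrt{q_x}-\sqrt{q_y}\big)^2\le\tfrac4{27}\big(q_x^{5/2}q_y^{1/2}+q_x^{1/2}q_y^{5/2}\big).
\]
Hence the second term is at most
\[
\frac4{27}\cdot\frac{8\pi}{3\sqrt3}\,\norm{q^{5/2}}_{L^{6/5}}\norm{q^{1/2}}_{L^6}=\frac{32\pi}{81\sqrt3}\int_{\R^3_+}q^3\dx .
\]
As $32\pi<101$ and $81\sqrt3>140$, the constant is less than $3/4$.
\end{proof}

\subsection{Curved walls}

\begin{Proposition}[{\bf Expansion inequality}]\label{Pwall}
For every $0\le q\in L^\infty(Q)$,
\begin{equation}\label{wall}
\nu\int q^2\Div\vZ[q]\ge\frac15\norm q_3^3-c\norm q_2^3 .
\end{equation}
\end{Proposition}

\begin{proof}
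Given a small $\eps>0$, choose finitely many smooth $\phi_j\ge0$ with $\sum\phi_j^3=1$ on $\overline Q$. Each $\phi_j$ is supported in a small ball that either lies in $Q$ or meets $\partial Q$ in a graph of slope at most $\eps$. Let $q_j=\phi_jq$ and $\vZ_j=\phi_j\vZ[q]$. Then $\Lam\vZ_j=\nabla q_j+\mathbf r_j$ with $\norm{\mathbf r_j}_2\le c_\eps\norm q_2$. By \eqref{ell},
\[
\norm{\nabla\vZ_j}_3\le c\norm{q_j}_3+c_\eps\norm q_2 ,
\]
where $c$ is independent of $\eps$.

Map the patch into $\R^3_+$ by a rigid motion followed by the volume preserving shear that flattens the graph. In the new variables,
\[
\Lam\vZ_j=\nabla q_j+\mathbf r_j+\Div\mathbb F_j,\qquad|\mathbb F_j|\le c\eps(|\nabla\vZ_j|+q_j),
\]
and the divergence of $\vZ_j$ changes by at most $c\eps|\nabla\vZ_j|$. Using the Newtonian potential, write $\mathbf r_j$ as the divergence of a field with norm at most $c_\eps\norm q_2$ in $L^2\cap L^3$. Estimate \eqref{ell} in the half-space and Lemma \ref{Lhalf} now give
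\[
\nu\int q_j^2\Div\vZ_j\ge\Big(\frac14-c\eps\Big)\norm{q_j}_3^3-c_\eps\norm q_3^2\norm q_2 .
\]
We have $\sum q_j^3=q^3$. Also $\sum q_j^2\Div\vZ_j=q^2\Div\vZ[q]$, because $\sum\phi_j^2\nabla\phi_j=0$. Fix $\eps$ small, sum over $j$ and apply Young's inequality.
\end{proof}

\subsection{A corrector at the wall}

The function $\mathsf Hq$ need not be bounded for bounded $q$, so $\vZ[q]$ need not be admissible. We correct it as follows. Given $\kappa,K\ge1$, put $p_*=(\kappa+\kappa^2)K$ and define $q=q_K(\vr)\ge0$ by
\[
q+q^2/K=p\quad\text{if }p\le p_*,\qquad q=\kappa K\quad\text{if }p\ge p_* .
\]
Since $q$ is a concave function of $p$, we have $0\le\vr q'\le\gamma q$. Moreover,
\begin{equation}\label{qK}
K(p-q)=q^2+K(p-p_*)^+ .
\end{equation}
Let $h=\mathsf Hq$, let $\overline h$ be the pointwise projection of $h$ onto $[-\kappa^2K,\kappa K/4]$, and set
\[
\vZ=\vZ[q],\qquad\vY=\nu^{-1}\mathcal B_1(h-\overline h).
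\]

\begin{Lemma}\label{Lcor}
There is $\kappa$ such that, for every $K\ge1$, the field $\vZ+\vY$ is admissible and the following holds for a.a.\ $t$:
\begin{gather}
\norm{\nabla\vZ}_r+\norm{\nabla\vY}_r\lesssim\norm q_r\quad(1<r<\infty),\qquad K\norm{\nabla\vY}_2^2\lesssim\norm q_3^3,\label{c1}\\
\int q^2\Div(\vZ+\vY)-K\fa(\vY,\vY)\ge\frac1{6\nu}\norm q_3^3-c\norm q_2^3,\label{c2}\\
\nu\Div(\vZ+\vY)\ge\tfrac34K-c\norm q_2\quad\text{on }\{p\ge p_*\}.\label{c3}
\end{gather}
Furthermore, $\partial_t(\vZ+\vY)=\mathcal T\vu$ for a linear operator $\mathcal T=\mathcal T(t)$ satisfying
\begin{equation}\label{c4}
\norm{\mathcal T\vf}_s\lesssim\norm q_r\norm{\nabla\vf}_{r_1},\qquad\frac1s=\frac1r+\frac1{r_1}-\frac1n,\quad2\le r_1<n,\quad2<r\le\infty,
\end{equation}
for $\vf\in W_0^{1,r_1}$.
\end{Lemma}

\begin{proof}
The constants in this proof do not depend on $\kappa$. We have
\[
\nu\Div(\vZ+\vY)=q-\overline h-\mathcal M_1(h-\overline h),\qquad\norm{\mathcal M_1(h-\overline h)}_\infty\lesssim\norm q_2 .
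\]
So the divergence is bounded and \eqref{c3} holds. Next, since $q\le\kappa K$,
\[
K|h-\overline h|^2\le4\kappa^{-1}|h|^3,\qquad q^2(h-\overline h)\ge-\kappa^{-2}|h|^3 .
\]
As $\norm h_r\lesssim\norm q_r$, we obtain \eqref{c1} from \eqref{ell} and \eqref{conv}. For large $\kappa$ we obtain \eqref{c2} from \eqref{wall}.

By \eqref{ren}, $\Dt\int q\phi=\mathcal Q(\vu,\phi)$ for $\phi\in C^1(\overline Q)$, where
\[
\mathcal Q(\vf,\phi)=\int q\,\vf\cdot\nabla\phi+\int(q-\vr q')\,\phi\Div\vf .
\]
Let $1/k=1/r+1/r_1<1$ and ${\rm d}_Q=\dist(\cdot,\partial Q)$. The inequalities of Sobolev and Hardy give
\[
\norm{q\vf}_s+\norm{q\nabla\vf}_k+\norm{q\vf/{\rm d}_Q}_k\lesssim\norm q_r\norm{\nabla\vf}_{r_1}.
\]
Define $\dot\vZ[\vf]$ and $\dot h[\vf]$ by
\[
\int\dot\vZ[\vf]\cdot\vp=-\mathcal Q(\vf,\Div\Lam^{-1}\vp),\qquad\int\dot h[\vf]\,\phi=\mathcal Q(\vf,\mathsf H\phi),\qquad\vp,\phi\in C_c^\infty(Q).
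\]
By self-adjointness, $\partial_t\vZ=\dot\vZ[\vu]$ and $\partial_th=\dot h[\vu]$. The operator $\Div\Lam^{-1}$ maps $L^{s'}$ into $W^{1,s'}\subset L^{k'}$. The interior gradient estimate for harmonic functions gives $\norm{{\rm d}_Q\nabla\mathsf H\phi}_{k'}\lesssim\norm{\mathsf H\phi}_{k'}\lesssim\norm\phi_{k'}$. Hence
\[
\norm{\dot\vZ[\vf]}_s+\norm{\dot h[\vf]}_k\lesssim\norm q_r\norm{\nabla\vf}_{r_1}.
\]
By the chain rule, $\mathcal T\vf=\dot\vZ[\vf]+\nu^{-1}\mathcal B_1(1_{\{h\ne\overline h\}}\dot h[\vf])$ has the required properties. The case $r_1=2$, $r=\infty$ completes the proof of admissibility.
\end{proof}

From now on $\kappa$ is fixed. We have $s^\gamma p(\vr)\le p(s\vr)\le sp(\vr)$ for $0\le s\le1$, and $\vr p'\approx p\approx\vr^\gamma$ where $p\ge1$. Integrating these relations we find, for $K\ge1$,
\begin{align}
q\approx\min(p,K),\qquad K\mathcal P_q&\approx p\min(p,K)&&\text{if }q=q_K,\label{eq1}\\
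(p-4K)^+\lesssim\mathcal P_q&\lesssim(p-3K)^+&&\text{if }q=\min(p,3K).\label{eq2}
\end{align}

\section{Estimates of large pressures}\label{C}

Let $0<\delta\le1$, $0<\tau_0\le t_0<T$ and $\tau_0^{1-\theta}\le\delta$. In this section we suppose that
\begin{equation}\label{H}
\frac1\tau\int_{t_0-\tau}^{t_0}\norm{\nabla\vu}_2^2\dt+\Big(\frac1\tau\int_{t_0-\tau}^{t_0}\norm\vB_{W^{1,2}}^2\dt\Big)^{n/2}\le\delta\tau^{\theta-1}\qquad\text{for }0<\tau\le\tau_0 .
\end{equation}
Note that $\delta\tau^{\theta-1}\ge1$, so the mean value of $D$ is also at most $2\delta\tau^{\theta-1}$. Large pressures are measured by
\[
X_K(t)=\int p\min(p,K),\qquad e_K(t)=\int(p-K)^+ .
\]
To a pressure level $K\ge1$ and a time $\tau\ge1/K$ we associate the density $\overline\vr=K^{1/\gamma}$ and the acoustic length $\ell=\tau(K/\overline\vr)^{1/2}$. Then
\begin{equation}\label{sc}
\overline\vr\ell^2=K\tau^2,\qquad\tau\le\ell,\qquad\tau^\theta\le\ell^n/\tau\le K\ell^n,\qquad K^2\ell^n=K^{1-\theta}(K\tau)^n .
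\end{equation}

\begin{Lemma}\label{Lstep}
Assume \eqref{H}. Let $1/K\le\tau\le\tau_0$, $\ell\le1$ and $0<\eta\le1$. If $X_K\le\eta K^2\ell^n$ a.e.\ in $I=(t_0-\tau,t_0)$, then
\[
e_{4K}\lesssim(\eta^2+\delta^{1/2})K\ell^n\qquad\text{a.e.\ in }(t_0-\tau/2,t_0).
\]
\end{Lemma}

\begin{proof}
We use the scaled norms $|f|_r=\ell^{-n/r}\norm f_r$. By hypothesis, $|\{p>K\}|\le\eta\ell^n$ and $\int_{\{p>K\}}p\dx\le\eta K\ell^n$. Therefore
\begin{equation}\label{rho}
\int\vr|f|\lesssim\overline\vr\ell^n\big(|f|_1+|f|_{\gamma'}\big).
\end{equation}
Let $A(t)=\ell|\nabla\vu|_2$. Then $|\vu|_{2^*}\lesssim A$. By \eqref{H} and \eqref{sc}, the mean value of $A^2$ over $I$ is at most $\delta\ell^2/\tau^2$.

{\bf Step 1: a bound in the mean.}
Let $\beta(\vr)=\beta_0(p/K)$, where $\beta_0$ is smooth, $0\le\beta_0\le1$, $\beta_0=0$ on $[0,2]$ and $\beta_0=1$ on $[3,\infty)$. Set $\vp=\mathcal B_\ell\beta$. By \eqref{ren}, \eqref{conv} and \eqref{GN}, $\vp$ is admissible, $|\vp|_1\lesssim\ell$, and
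\[
|\vp|_r+\ell|\nabla\vp|_r\lesssim\ell\quad(1<r<\infty),\qquad|\partial_t\vp|_r\lesssim A\quad(1<r\le2^*).
\]
Since $0\le\mathcal M_\ell\beta\lesssim\eta$,
\[
\int p\Div\vp=\int(p-K)(\beta-\mathcal M_\ell\beta)\ge e_{3K}-c\eta e_K\ge e_{3K}-c\eta^2K\ell^n .
\]
We test \eqref{p2} by $\chi(t)\vp$. The cut-off $\chi$ is supported in the first half of $I$, equals one on an interval $I'$ of length $\tau/4$, and satisfies $|\chi'|\lesssim1/\tau$. By \eqref{rho}, H\"older's inequality and $1/\gamma<2/n$, the remaining terms satisfy
\begin{gather*}
\int\vr\Big(\frac{|\vu||\vp|}\tau+|\vu||\partial_t\vp|+|\vu|^2|\nabla\vp|+|\vp|\Big)\lesssim\overline\vr\ell^n\Big(\frac{A\ell}\tau+A^2+\ell\Big),\\
\int\big(|\nabla\vu|+|\vB|^2\big)|\nabla\vp|\lesssim\ell^{n-1}A+\ell^2D .
\end{gather*}
By \eqref{sc} and $\tau\le\delta$, their mean values over $I$ are $\lesssim\delta^{1/2}K\ell^n$. Chebyshev's inequality provides a time $s\in I'$, outside the null set of Lemma \ref{Lrel}, with
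\[
e_{3K}(s)\lesssim(\eta^2+\delta^{1/2})K\ell^n,\qquad D(s)+\norm{\vB(s)}_{W^{1,2}}^n\lesssim\delta\tau^{\theta-1}.
\]

{\bf Step 2: a uniform bound.}
We apply Lemma \ref{Lrel} with
\[
q=\min(p,3K),\qquad\vv=\mathcal M_\ell\vu(s),\qquad\vC=\vB(s).
\]
For $2\le r\le2^*$ and $2\le k\le\infty$,
\[
|\vu(s)-\vv|_r+\norm\vv_\infty+\ell|\nabla\vv|_k\lesssim A(s)\lesssim\delta^{1/2}\ell/\tau .
\]
In particular $\norm{\nabla\vv}_\infty\lesssim1/\tau$. By \eqref{rho} and \eqref{eq2}, $\mathcal R(s)\lesssim(\eta^2+\delta^{1/2})K\ell^n$.

We estimate the right-hand side of \eqref{rel}. The convective term is
\[
\lesssim\frac{\mathcal R}\tau+\tau\int\vr\big(|\vv|^2|\nabla\vv|^2+1\big)\lesssim\frac{\mathcal R}\tau+\frac{\delta K\ell^n}\tau .
\]
The viscous and resistive terms are bounded from above by $cD(s)$. We have $p-q\le(p-4K)^++q$ and $\norm q_2\lesssim K\ell^{n/2}$, so the pressure terms are
\[
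\lesssim\mathcal R/\tau+K\ell^{n/2}\big(\norm{\nabla\vu}_2+\norm{\nabla\vv}_2\big).
\]
By \eqref{max} and \eqref{GN}, the last two terms of \eqref{rel} are
\[
\lesssim\frac{\mathcal R}\tau+\norm\vC_4^2\big(\norm{\nabla\vv}_2+\norm{\nabla\vu}_2\big)+\norm{\nabla\vu}_2\norm\vC_{W^{1,2}}\norm{\vB-\vC}_2^{2-\frac n2}\norm{\vB-\vC}_{W^{1,2}}^{\frac n2-1}.
\]
Here $\norm\vC_4^4\lesssim\norm\vC_{W^{1,2}}^n\lesssim\delta\tau^{\theta-1}$. Also $\norm\vC_{W^{1,2}}^{4/(4-n)}\lesssim1/\tau$, because $\theta>\frac n2-1$. By Young's inequality the last display is $\lesssim\mathcal R/\tau+D+\delta\tau^{\theta-1}$.

Apart from $\mathcal R/\tau$, each of these bounds has integral $\lesssim\delta^{1/2}K\ell^n$ over $I$. Gronwall's lemma and \eqref{eq2} give the claim.
\end{proof}

\begin{Proposition}[{\bf Smallness of large pressures}]\label{Psmall}
For each sufficiently small $\eta>0$ there is $\delta\in(0,\eta]$ with the following property. If \eqref{H} holds, then
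\[
X_{K_0}\le\eta K_0^{1-\theta}\qquad\text{a.e.\ in }(t_0-1/K_0,t_0),
\]
where $K_0\ge\max(2,1/\tau_0)$ depends only on $\eta$, $\tau_0$ and the fixed parameters.
\end{Proposition}

\begin{proof}
Choose $\Upsilon\ge8$ with $\Upsilon^{1-\theta}\ge9\cdot2^n$. Suppose that $(K,\tau)$ satisfies the hypotheses of Lemma \ref{Lstep}. If $\eta$ and then $\delta$ are small enough, we get on $(t_0-\tau/2,t_0)$
\[
X_{\Upsilon K}\le8X_K+2\Upsilon Ke_{4K}\le9\eta K^{1-\theta}(K\tau)^n .
\]
Define $K'=\Upsilon K$ and $\tau'$ by $K'\tau'=\max(K\tau/2,1)$. Then $\tau'\le\tau/2$, and by \eqref{sc} the acoustic length decreases. The last bound is at most $\eta K'^{1-\theta}(K'\tau')^n$. So $(K',\tau')$ satisfies the hypotheses of Lemma \ref{Lstep} as well.

We start from $\ell=1$, that is $\tau=K^{-(\gamma-1)/(2\gamma)}$, with $K\ge2$ so large that $\tau\le\tau_0$ and $X_K\le cK\le\eta K^2$. After finitely many steps we reach $K\tau=1$.
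\end{proof}

\section{A regularized Hoff functional}\label{Y}

\subsection{Definition}

Let $\mathcal A\ge0$ be the self-adjoint operator in $L^2$ given by the form $\norm{\Curl\vC}_2^2+\norm{\Div\vC}_2^2$ on $\mathcal V$. Its form domain and its domain embed into $W^{1,2}$ and $W^{2,2}$, respectively, and its resolvent preserves solenoidal fields \cite[Chapter 5]{Tay}. Since $\Curl\Curl\vB_B=0$, the field $\Curl\vB_B$ is orthogonal to $\Curl\mathcal V$. For $K\ge1$ we set
\[
\vC=\vB_B+K(K+\mathcal A)^{-1}(\vB-\vB_B),\qquad\vy=K(\vC-\vB)=-\mathcal A(\vC-\vB_B).
\]
By \eqref{p3},
\begin{equation}\label{Ct}
\int\partial_t\vC\cdot\vp=\zeta\int\vy\cdot\vp+\int(\vu\times\vB)\cdot\Curl\vp_K,\qquad\vp_K=K(K+\mathcal A)^{-1}\vp .
\end{equation}
Here $\norm{\vp_K}_2\le\norm\vp_2$ and, by \eqref{GN}, $\norm{\nabla\vp_K}_n\lesssim K^{n/4}\norm\vp_2$. For fixed $K$ it follows that $\vC\in L^\infty(0,T;W^{2,2})$ and $\partial_t\vC\in L^2((0,T)\times Q)$.

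With $q=q_K$ and $\vZ,\vY$ as in Lemma \ref{Lcor}, the field
\[
\vU=\vZ+\vY+\vZ_B,\qquad\vZ_B=-\Lam^{-1}\Div\mathbb M(\vC),
\]
is therefore admissible. Let $\mathcal K=\{\vw\in W_0^{1,\infty}:|\nabla\vw|\le K/(8\nu)\}$ and define
\begin{align}
\Phi_K(t)=1&+\min_{\vw\in\mathcal K}\Big\{\frac K2\int\vr|\vw+\vU-\vu|^2+\frac12\fa(\vw,\vw)\Big\}+K\int\mathcal P_q(\vr)\nonumber\\
&+\frac K2\norm{\vB-\vC}_2^2+\frac12\norm{\Curl\vC}_2^2+\norm\vC_4^4 .\label{Phi}
\end{align}
Below, $\vw=\vw(t)$ is the unique minimizer, $\vv=\vw+\vU$, and $\vz=K(\vv-\vu)$. The field $\vz$ plays the role of the acceleration. The associated dissipation is
\[
\mathcal D_K=\mathcal D_K^0+\frac1K\big(\norm{\nabla\vz}_2^2+\norm{\nabla\vy}_2^2\big),\qquad
\mathcal D^0_K=\int\big(\vr|\vz|^2+p\min(p,K)^2+|\vy|^2\big).
\]

\begin{Lemma}\label{Linit}
Let $\Psi_K=1+\norm{\nabla\vu}_2^2+\norm\vB_{W^{1,2}}^n+X_K$. If $\Psi_K(t)\le K^{1-\theta}$, then $\Phi_K(t)\lesssim\Psi_K(t)$.
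\end{Lemma}

\begin{proof}
By \eqref{eq1}, \eqref{GN} and the spectral theorem, all terms of \eqref{Phi} other than the minimum are $\lesssim\Psi_K$. So is $\norm{\nabla\vU}_2^2$. As a competitor we take the Lipschitz truncation $\vw_0\in\mathcal K$ of $\vf=\vu-\vU$. By \eqref{lip}, $\norm{\nabla\vw_0}_2^2\lesssim\Psi_K$, and the set $S=\{\vw_0\ne\vf\}$ satisfies
\[
|S|\lesssim\Psi_K/K^2,\qquad\int_Sp\dx\le K|S|+X_K/K\lesssim\Psi_K/K .
\]
Thus
\[
K\int\vr|\vw_0-\vf|^2\le K\norm\vr_{L^\gamma(S)}|S|^{\frac2n-\frac1\gamma}\norm{\vw_0-\vf}_{2^*}^2\lesssim(\Psi_KK^{\theta-1})^{2/n}\,\Psi_K .\qedhere
\]
\end{proof}

\subsection{Stability}

\begin{Proposition}[{\bf Bounds uniform in $K$}]\label{Pstab}
There is $\eps_0>0$ with the following property. Let $1\le\Lambda\le K$. For a.a.\ $s$ such that $3\Phi_K(s)\le\eps_0\Lambda^{1-\theta}$, and a.a.\ $t\in(s,s+1/\Lambda)\cap(0,T)$,
\begin{equation}\label{stab}
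\Phi_K(t)+K\fd((s,t))+c\int_s^t\mathcal D_K\le3\Phi_K(s).
\end{equation}
Moreover, with $\vW=\Lam^{-1}(\vr\vz)$, we have at these times
\begin{equation}\label{by}
\begin{gathered}
\norm{\nabla\vv}_2^2+\norm\vC_{W^{1,2}}^2\lesssim\Phi_K,\\
\norm{\nabla\vv}_3^3+\norm\vC_{W^{2,2}}^2+K\norm{\nabla(\vu-\vW-\vZ-\vZ_B)}_2^2\lesssim\mathcal D_K+\Lambda\Phi_K .
\end{gathered}
\end{equation}
\end{Proposition}

\begin{proof}
We omit the index $K$.

{\bf Step 1: the time derivative.}
For a fixed $\vw_0\in\mathcal K$, let $\Phi^{\vw_0}$ be the expression \eqref{Phi} evaluated at $\vw_0$ instead of the minimizer. By Lemma \ref{Lrel},
\[
\Dt\Phi^{\vw_0}+K\fd=\mathcal G(t,\vw_0),
\]
where $\mathcal G$ is the integral over $Q$ of a polynomial in $(\vw_0,\nabla\vw_0)$ with coefficients in $L^1((0,T)\times Q)$. Add a distribution function of $K\fd$ to each $\Phi^{\vw_0}$. Off a common null set we obtain functions whose derivatives have a common integrable majorant. Their minimum is therefore absolutely continuous. At a Lebesgue point of the coefficients all these functions are differentiable. If the minimum is differentiable there too, it has the same derivative as the member that attains it. Hence
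\[
\Dt\Phi+K\fd=\mathcal G(t):=\mathcal G(t,\vw(t)),\qquad\mathcal G\in L^1(0,T).
\]
To compute $\mathcal G$ we multiply \eqref{rel} by $K$ and insert $\vu=\vv-\vz/K$ and $\vB=\vC-\vy/K$. We use
\begin{gather*}
\fa(\vZ,\vz)=\int q\Div\vz,\qquad\fa(\vZ_B,\vz)=-\int(\vz\times\vC)\cdot\Curl\vC,\\
\fa(\vW,\vz)=-\int\vr|\vz|^2,\qquad\frac12\Dt\norm{\Curl\vC}_2^2=-\int\vy\cdot\partial_t\vC .
\end{gather*}
With the notation $\mathcal N\vf=\mathcal T\vf+\vf\cdot\nabla\vv$, the result is
\begin{equation}\label{G}
\mathcal G+\int\vr|\vz|^2+\frac1K\fa(\vz,\vz)+\zeta\norm\vy_2^2+\frac\zeta K\norm{\Curl\vy}_2^2=I_1+\dots+I_5,
\end{equation}
where
\begin{align*}
I_1&=\fa(\vw-\vW,\vz),\qquad I_2=\fa(\vY,\vz)-K\int(p-q)\Div\vv,\qquad I_3=\int\vr\vz\cdot(\mathcal N\vu-\vg),\\
I_4&=-\int\Curl(\vv\times\vC)\cdot\vy+\frac1K\int(\vv\times\vy)\cdot\Curl\vy-\frac1K\int(\vz\times\vy)\cdot\Curl\vC,\\
I_5&=\int\partial_t\mathbb M(\vC):\nabla\vW+4\int|\vC|^2\vC\cdot\partial_t\vC .
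\end{align*}
The first term of $I_5$ is $\int\vr\vz\cdot\partial_t\vZ_B$.

{\bf Step 2: scales.}
Fix a time at which $\Phi\le\eps\Lambda^{1-\theta}$, where $\eps\le1$. We write $o(1)$ for a quantity that tends to zero with $\eps$, uniformly in $K$, $\Lambda$ and $t$. Let
\[
\omega=\Lambda+\mathcal D^0/\Phi,\qquad V=\Phi/\omega^2,\qquad\mathcal S=\mathcal D+\Lambda\Phi\ge\Phi\omega .
\]
Our goal is $\mathcal G+c\mathcal D\le o(1)\mathcal S$. By \eqref{Phi} and \eqref{eq1}, $X_K\lesssim\Phi$ and $\mathcal D^0\lesssim K\Phi$. Hence
\[
\Lambda\le\omega\lesssim K,\qquad1\le\Phi\le\eps\omega,\qquad\omega^{1+\frac1\gamma}V^{\frac2n}=(\Phi\omega^{\theta-1})^{\frac2n}\le\eps^{\frac2n}.
\]
Also $\norm q_2^2\lesssim\Phi$ and $\norm q_3^3\lesssim\Phi\omega$. We split $\vr=\vr_1+\vr_2$ with $\vr_1=\vr1_{\{p\le K\}}$, and put $m_1=2\gamma$, $m_2=\gamma$. Then $\vr_1\lesssim q^{1/\gamma}$ and $\norm{\vr_2}_\gamma^\gamma\lesssim\mathcal D^0/K^2$, so that
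\begin{equation}\label{r12}
\norm{\vr_1}_{m_1}\lesssim\omega^{\frac1\gamma}V^{\frac1{m_1}},\qquad
\norm{\vr_2}_{m_2}\lesssim\Big(\frac\omega K\Big)^{\frac2\gamma}\omega^{\frac1\gamma}V^{\frac1{m_2}} .
\end{equation}
Next, $\norm\vC_{W^{1,2}}^2\lesssim\Phi$ and $\norm\vC_{W^{2,2}}^2\lesssim\Phi\omega$. Choose $r_0\in(n,6]$ with $1-\frac n{r_0}\le\frac n{2\gamma}$. By \eqref{ell} and \eqref{GN},
\begin{equation}\label{Cinf}
\norm\vC_\infty^2+\norm{\nabla\vC}_n^2+\norm{\nabla\vZ_B}_\infty\lesssim\norm\vC_{W^{1,r_0}}^2\lesssim\Phi\omega^{\frac n2-\frac n{r_0}}\le\Phi\omega^\theta\le\eps\omega .
\end{equation}

{\bf Step 3: the minimizer.}
Let $\vW_i=\Lam^{-1}(\vr_i\vz)$ and $\frac1{s_i}=\frac12+\frac1{2m_i}-\frac1n$. By \eqref{exp}, $s_1>4$, $s_2>2$ and $3-s_2\le s_2/\gamma$. Estimate \eqref{ell} and the Sobolev embedding give $\norm{\nabla\vW_i}_{s_i}\lesssim\norm{\vr_i}_{m_i}^{1/2}(\Phi\omega)^{1/2}$. By \eqref{r12},
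\[
\norm{\nabla\vW_1}_{s_1}\lesssim\eps^{\frac1n}\omega V^{\frac1{s_1}},\qquad
\norm{\nabla\vW_2}_{s_2}\lesssim\eps^{\frac1n}\Big(\frac\omega K\Big)^{\frac1\gamma}\omega V^{\frac1{s_2}} .
\]
For $\alpha>0$, $s\ge2$ and $x>\alpha\omega/2$ we have
\[
x^2\min(x,K)\le c_\alpha x^s\omega^{3-s}(K/\omega)^{(3-s)^+}.
\]
At each point one of the $|\nabla\vW_i|$ is at least $|\nabla\vW|/2$. It follows that
\begin{equation}\label{tail}
\int_{\{|\nabla\vW|>\alpha\omega\}}|\nabla\vW|^2\min(|\nabla\vW|,K)\dx\le c_\alpha\eps^{2/n}\Phi\omega .
\end{equation}
The variational inequality for $\vw$ reads $\fa(\vw-\vW,\vw_0-\vw)\ge0$ for all $\vw_0\in\mathcal K$. So $\vw$ is the projection of $\vW$ onto $\mathcal K$ with respect to $\fa$. By \eqref{lip}, \eqref{tail} and $\omega\lesssim K$,
\begin{equation}\label{wW}
K\norm{\nabla(\vw-\vW)}_2^2=o(1)\Phi\omega .
\end{equation}
In particular $I_1=o(1)\mathcal S$ and $\norm{\nabla\vW}_2^2\lesssim\Phi$.

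Wherever $|\nabla\vw|>2\alpha\omega$, one of $|\nabla\vW|$ and $|\nabla(\vw-\vW)|$ is at least $|\nabla\vw|/2$. As $|\nabla\vw|\lesssim K$ and $\norm{\nabla\vw}_2^2\lesssim\Phi$, we get $\norm{\nabla\vw}_3^3\lesssim(\alpha+c_\alpha o(1))\Phi\omega$. Since $\alpha$ is arbitrary,
\begin{equation}\label{w3}
\norm{\nabla\vw}_3^3=o(1)\Phi\omega .
\end{equation}
Put $F=q+|\nabla\vv|$. We combine \eqref{w3}, \eqref{c1}, \eqref{Cinf} and $\norm{\nabla\vZ_B}_2^2\lesssim\norm\vC_4^4\le\Phi$ with the bound $q+|\nabla\vw|\lesssim K$. Interpolation yields
\begin{equation}\label{F}
\norm F_r\lesssim\omega V^{\frac1r}\Big(\frac K\omega\Big)^{(1-\frac3r)^+},\qquad
\norm F_r\lesssim K\Big(\frac\Phi{K^2}\Big)^{\frac1r}\qquad(2\le r<\infty).
\end{equation}
Relations \eqref{F}, \eqref{wW} and \eqref{c1} give \eqref{by}.

{\bf Step 4: the pressure.}
For small $\eps$ we have, on $\{p\ge p_*\}$,
\[
\nu\Div\vv\ge\tfrac34K-\tfrac14K-c\eps\omega\ge\tfrac14K
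\]
by \eqref{c3}, \eqref{Cinf} and the definition of $\mathcal K$. Hence \eqref{qK}, \eqref{c2} and Young's inequality give
\[
I_2\le\frac{\fa(\vz,\vz)}{4K}-\frac{\norm q_3^3}{6\nu}-\frac{K^2}{4\nu}\int(p-p_*)^++c\norm q_2^3+c\int q^2\big(|\nabla\vw|+|\nabla\vZ_B|\big).
\]
The last two terms are $o(1)\Phi\omega$, by $\Phi\le\eps\omega$, \eqref{w3} and \eqref{Cinf}. Thus
\[
I_2\le\frac{\fa(\vz,\vz)}{4K}-c\int p\min(p,K)^2+o(1)\mathcal S .
\]

{\bf Step 5: the convective term.}
Since $\mathcal S\ge1/\eps$, the term containing $\vg$ is $o(1)\mathcal S$. To get $I_3=o(1)\mathcal S$ it suffices to show that $\int\vr|\mathcal N\vf|^2=o(1)\mathcal S$ for $\vf=\vv$ and for $\vf=\vz/K$. The operator $\mathcal N$ satisfies \eqref{c4} with $F$ in place of $q$.

For $\vf=\vv$, fix $r_1\in[2,n)$ so close to $n$ that $\iota=\frac2{r_1}-\frac2n\le\frac13(1-\frac1\gamma)$. Define $r\in(2,3]$ by $(2+\frac1\gamma)\frac1r=1-\iota$. Then, by \eqref{F},
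\[
\int\vr_1|\mathcal N\vv|^2\lesssim\norm F_r^{2+\frac1\gamma}\norm F_{r_1}^2\lesssim\omega^{4+\frac1\gamma}V^{1+\frac2n}\le\eps^{\frac2n}\Phi\omega .
\]
Next define $r$ by $\frac2r=1-\frac1\gamma-\iota$. Then $2-\frac6r\le\frac2\gamma$, so the factor $(\omega/K)^{2/\gamma}$ in \eqref{r12} compensates for the loss in \eqref{F}:
\[
\int\vr_2|\mathcal N\vv|^2\lesssim\norm{\vr_2}_\gamma\norm F_r^2\norm F_{r_1}^2\lesssim\omega^{4+\frac1\gamma}V^{1+\frac2n}\le\eps^{\frac2n}\Phi\omega .
\]
For $\vf=\vz/K$ we take $r_1=2$ and $\frac2r=\frac2n-\frac1{m_i}$. As $\norm{\vr_i}_{m_i}\lesssim K^{1/\gamma}(\Phi/K^2)^{1/m_i}$, the second bound in \eqref{F} gives
\[
\int\vr_i|\mathcal N\vf|^2\lesssim\norm{\vr_i}_{m_i}\norm F_r^2\,\frac{\mathcal D}K\lesssim(\Phi K^{\theta-1})^{\frac2n}\mathcal D\le\eps^{\frac2n}\mathcal D .
\]

{\bf Step 6: the magnetic terms.}
By \eqref{Cinf}, $\norm{\Curl(\vf\times\vC)}_2\lesssim(\eps\omega)^{1/2}\norm{\nabla\vf}_2$ for $\vf\in W_0^{1,2}$. We have $\norm{\nabla\vy}_2^2+\norm{\nabla\vz}_2^2\le K\mathcal S$, and $\norm\vy_n^2\lesssim K^{n/2-1}\mathcal S$ by \eqref{GN}. Finally $\Phi K^{n/2-2}\le\Phi K^{\theta-1}\le\eps$. Consequently,
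\[
|I_4|\lesssim(\eps\omega\Phi\mathcal S)^{1/2}+\frac{\norm\vy_n}K\big(\norm\vv_{2^*}\norm{\nabla\vy}_2+\norm\vz_{2^*}\norm{\nabla\vC}_2\big)\lesssim\eps^{1/2}\mathcal S .
\]
Next, $\norm{\nabla\vu}_2^2\lesssim\Phi+\mathcal D/K\lesssim\mathcal S/\omega$ and $\norm\vy_2^2\le\Phi\omega$. Inserting $\vB=\vC-\vy/K$ in \eqref{Ct} we find
\[
\norm{\partial_t\vC}_2\lesssim\norm\vy_2+(\eps\omega)^{1/2}\norm{\nabla\vu}_2+K^{\frac n4-1}\norm{\nabla\vu}_2\norm\vy_2\lesssim\mathcal S^{1/2}.
\]
Therefore
\[
|I_5|\lesssim\norm\vC_\infty\big(\norm{\nabla\vW}_2+\norm\vC_4^2\big)\norm{\partial_t\vC}_2\lesssim\eps^{1/2}\mathcal S .
\]

{\bf Step 7: conclusion.}
Inserting these bounds in \eqref{G} gives $\mathcal G+c\mathcal D\le o(1)(\mathcal D+\Lambda\Phi)$. So there is $\eps_0$ such that
\[
\mathcal G+c\mathcal D\le\Lambda\Phi\qquad\text{a.e.\ on }\{\Phi\le\eps_0\Lambda^{1-\theta}\}.
\]
The function $\Phi(s)+\int_s^t\mathcal G$ is continuous in $t$ and equals $\Phi(t)+K\fd((s,t))$ a.e. As long as it stays below $\eps_0\Lambda^{1-\theta}$, its sum with $c\int_s^t\mathcal D$ is at most $e^{\Lambda(t-s)}\Phi(s)$. Since $e<3$, it does not reach that level before the time $s+1/\Lambda$.
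\end{proof}

\section{Regularity for the deterministic problem}\label{D}

\begin{Definition}[{\bf Regular time}]\label{Dreg}
A time $t_0\in(0,T)$ is regular if it lies in an open interval $J$ such that $\fd(J)=0$ and
\begin{gather}
\nabla\vu,\ p\in L^\infty(J;L^2(Q))\cap L^3(J\times Q),\qquad\vB\in L^\infty(J;W^{1,4}(Q))\cap L^2(J;W^{2,2}(Q)),\label{R1}\\
\vr\in L^\infty(J\times Q'),\qquad\vu\in L^2(J;W^{1,6}(Q'))\qquad\text{for each open }Q'\Subset Q .\label{R2}
\end{gather}
All other times are called singular. They form a relatively closed set $\Sigma\subset(0,T)$.
\end{Definition}

\begin{Theorem}[{\bf Regularity criterion}]\label{Tcrit}
There is $\delta>0$ such that \eqref{H} implies that $t_0$ is regular. One may take $J=(t_0-\tau_1,t_0+\tau_1)\cap(0,T)$. Apart from the fixed parameters, $\tau_1$ depends only on $\tau_0$, and the norms in \eqref{R1}, \eqref{R2} are bounded in terms of $\tau_0$ and $Q'$.
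\end{Theorem}

\begin{proof}
{\bf Step 1: a time with square integrable pressure.}
Let $\eta$ be small, and take $\delta$ and $K_0$ from Proposition \ref{Psmall}. Put $\Theta=\eta K_0^{1-\theta}$, $\Lambda=K_0/2$ and $K_j=2^jK_0$. By \eqref{H} and Chebyshev's inequality, there is a set $S_0\subset(t_0-\frac1{K_0},t_0-\frac1{2K_0})$ with $|S_0|\ge\frac1{4K_0}$ on which $\Psi_{K_0}\le\alpha_0\Theta$. Here $\alpha_0$ is an absolute constant.

Suppose that $\Psi_{K_j}\le\alpha_j\Theta$ on a set $S_j\subset S_0$ of positive measure, and that $\alpha_j\eta$ is small. Apply Lemma \ref{Linit} and Proposition \ref{Pstab} at times $s\in S_j$ tending to the essential infimum of $S_j$. This gives
\[
\int_{S_j}\mathcal D_{K_j}\dt\le c_1\alpha_j\Theta .
\]
Let $S_{j+1}=\{s\in S_j:\mathcal D_{K_j}(s)\le32\,c_12^{j/2}K_0\alpha_j\Theta\}$. Then $|S_j\setminus S_{j+1}|\le2^{-j/2}/(32K_0)$. Since
\[
X_{2K}-X_K\le K\int_{\{p>K\}}p\dx\le\mathcal D_K/K,
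\]
we have $\Psi_{K_{j+1}}\le\alpha_{j+1}\Theta$ on $S_{j+1}$, where $\alpha_{j+1}=(1+32\,c_12^{-j/2})\alpha_j$. The sequence $\alpha_j$ is bounded independently of $\eta$. So for small $\eta$ the construction never stops, and $|\bigcap_jS_j|\ge\frac1{8K_0}$. We can thus find one time $s_0\in S_0$ at which Proposition \ref{Pstab} applies for all $K_j$.

{\bf Step 2: estimates up to the wall.}
Let $J_0=(t_0-\frac1{2K_0},t_0+\frac1{K_0})\cap(0,T)$. We let $K=K_j\to\infty$ in \eqref{stab} and \eqref{by}. First, $\fd(J_0)=0$. Monotone convergence gives the bounds on $p$ in \eqref{R1}. Since $\vv\to\vu$ and $\vC\to\vB$ in $L^2(J_0;W^{1,2})$, we also get the bounds on $\nabla\vu$, and $\vB\in L^\infty(J_0;W^{1,2})\cap L^2(J_0;W^{2,2})$. A subsequence of $\sqrt\vr\,\vz$ converges weakly to some $\vf$, and the last bound in \eqref{by} shows that
\begin{equation}\label{lame}
\Lam\vu=\nabla p-\Div\mathbb M(\vB)+\sqrt\vr\,\vf,\qquad\vf\in L^2(J_0\times Q).
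\end{equation}
From now on, time norms refer to $J_0$ with an arbitrarily short initial part removed, and we write $L^aL^b$ for $L^a_tL^b_x$.

The field $\vB-\vB_B$ solves $(\partial_t+\zeta\mathcal A)(\vB-\vB_B)=\Curl(\vu\times\vB)$, and
\[
\norm{\Curl(\vu\times\vB)}_2\lesssim\norm{\nabla\vu}_2\norm\vB_{W^{1,4}}.
\]
The domain of $\mathcal A^{7/8}$ embeds into $W^{7/4,2}\subset W^{1,4}$. So $e^{-\zeta t\mathcal A}$ maps $L^2$ to $W^{1,4}$ with norm $\lesssim t^{-7/8}$ for $t\le1$. The singular Gronwall lemma \cite[Lemma 7.1.1]{Hen} gives $\vB\in L^\infty W^{1,4}$. This completes \eqref{R1}. In particular, $\vB$ is H\"older continuous in $x$, uniformly in $t$.

{\bf Step 3: a transport equation in the interior.}
In the rest of the proof, constants may depend on $\tau_0$ and on the cut-off functions. We regard $Q$ as a subset of a torus $\T^3$, on which $R_{ij}=\partial_i\partial_j\Delta^{-1}$. Let $\chi\in C_c^\infty(Q)$ equal one on an open set $O$, and put
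\[
\psi=\Delta^{-1}\Div(\chi\vm),\qquad\mathcal C=\sum_{i,j}[\chi u_j,R_{ij}](\chi m_i),\qquad\delta_*=\frac{1-\theta}n\in\Big(0,\frac12\Big).
\]
By \eqref{R1}, $\vm\in L^\infty L^r$ with $\frac1r=\frac1{2\gamma}+\frac1{2^*}=\frac1n-\delta_*$. Hence $\psi$ is bounded. Multiply \eqref{p2} by $\chi$ and apply $\Delta^{-1}\Div$. We find that $\partial_t\psi\in L^2$ and
\[
\partial_t\psi+\vu\cdot\nabla\psi=\nu\Div\vu-p+\mathcal C+\mathcal C_0\qquad\text{in }O,
\]
where $\mathcal C_0\in L^\infty L^\infty_{\rm loc}(O)$. Indeed, $\mathcal C_0$ consists of mean values, of the bounded functions $R_{ij}(\chi\mathbb M_{ij}(\vB))$ and $\Delta^{-1}\Div(\chi\vr\vg)$, and of terms in which $R_{ij}$ or $\Delta^{-1}\Div$ acts on an element of $L^\infty L^1$ vanishing in $O$.

Let $\hat\vr=\vr e^{\psi/\nu}$, so that $\hat\vr\approx\vr$. As $\vr\in L^2$, we may mollify \eqref{p1}, use the chain rule and pass to the limit by Friedrichs' commutator lemma. For $G\in C^1[0,\infty)$ constant at infinity this gives
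\begin{equation}\label{tr}
\partial_t\big(\vr G(\hat\vr)\big)+\Div\big(\vr G(\hat\vr)\vu\big)=\nu^{-1}\vr\hat\vr G'(\hat\vr)\,(\mathcal C+\mathcal C_0-p)\qquad\text{in }O .
\end{equation}
We also use the commutator estimate of Coifman and Meyer \cite{CM} on $\T^3$:
\begin{equation}\label{CM}
\norm{[f,R_{ij}]g}_{W^{1,s}}\lesssim\norm f_{W^{1,r_1}}\norm g_{L^{r_2}},\qquad\tfrac1s=\tfrac1{r_1}+\tfrac1{r_2}<1,\quad r_1,r_2<\infty .
\end{equation}

{\bf Step 4: all powers of the pressure.}
Suppose that $p\in L^\infty L^k_{\rm loc}\cap L^{k+1}L^{k+1}_{\rm loc}$ for some $k\ge2$. By \eqref{R1} this holds for $k=2$. We prove it for $l=k+\delta_*$.

We have $\chi\vm\in L^\infty L^r$ with $\frac1r=\frac1{\gamma k}+\frac1{2^*}\le\frac1n-\delta_*$. By \eqref{lame}, $\Lam(\chi\vu)$ is the sum of $\nabla(\chi p)-\Div(\chi\mathbb M(\vB))$, of $\chi\sqrt\vr\,\vf$, and of terms in $L^\infty L^2$. Hence $\chi\vu=\vu_1+\vu_2$, where
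\begin{equation}\label{u12}
\vu_1\in L^{k+1}W^{1,k+1},\qquad\vu_2\in L^2W^{1,s},\qquad\frac1s=\frac12+\frac1{2\gamma k}-\frac1n .
\end{equation}
We split $\mathcal C=\mathcal C_1+\mathcal C_2$ accordingly. Since $k\ge2$ and $n\le3$,
\begin{gather*}
(k+1)\Big(\frac1{k+1}+\frac1r-\frac1n\Big)\le1-3\delta_*\le\frac kl,\\
2k\Big(\frac1s+\frac1r-\frac1n\Big)=\frac3\gamma+2k\Big(1-\frac3n\Big)\le1-6\delta_*\le\frac kl .
\end{gather*}
So \eqref{CM} and the Sobolev embedding give $\mathcal C_i\in L^{a_i}L^{b_i}$ with
\[
(a_1,b_1)=\Big(k+1,\frac{l(k+1)}k\Big),\qquad(a_2,b_2)=(2,2l).
\]
In both cases $b_i\ge l+1$ and $a_i=b_i/(b_i-l)$.

In \eqref{tr} we take $G(0)=0$ and $G'(x)=jx^{j-1}\beta(x/R)$, where $j=\gamma l-1$ and $\beta$ is a non-increasing cut-off equal to one near $0$. For $0\le\phi\in C_c^\infty(O)$ let
\[
\mathcal Y=\int\phi\,\vr G(\hat\vr),\qquad\mathcal Z=\int\phi\,\beta(\hat\vr/R)\,\vr^{\gamma(l+1)} .
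\]
As $G(x)\ge x^j\beta(x/R)$, H\"older's inequality gives
\[
\int\phi\,\beta(\hat\vr/R)\,\vr^{\gamma l}|\mathcal C_i|\lesssim\norm{\mathcal C_i}_{b_i}\,\mathcal Y^{1-\frac{l+1}{b_i}}\mathcal Z^{\frac l{b_i}} .
\]
By Young's inequality,
\[
\Dt\mathcal Y+c\mathcal Z\lesssim\Big(1+\sum_{i=1,2}\norm{\mathcal C_i}_{b_i}^{a_i}\Big)(1+\mathcal Y)+\int p^l|\vu||\nabla\phi| .
\]
The last term is integrable in time. Indeed, $l<k+\frac12$, $p^{k+1/2}\in L^2L^1_{\rm loc}$, and $\vu\in L^3L^b$ for every $b<\infty$. We start from a time at which the local $L^{k+1}$ norm of $p$ does not exceed its average, apply Gronwall's lemma and let $R\to\infty$. This proves the claim for $l$, and hence for all finite exponents.

{\bf Step 5: boundedness of the density.}
For large $k$, \eqref{u12} shows that $\chi\vu\in L^2W^{1,5}\subset L^2L^\infty$. Then $\chi\vm\in L^2L^{20}$, and \eqref{CM} gives $\mathcal C\in L^1W^{1,4}\subset L^1L^\infty$.

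Let $\dist(Q',\partial O)>2\alpha$ for a set $Q'\Subset O$. For a given starting time $s$ put
\[
\phi(t,x)=\Big(1-\frac1\alpha\dist(x,Q')-\frac1\alpha\int_s^t\norm{\chi\vu}_\infty\Big)^+ .
\]
Then $\partial_t\phi+\vu\cdot\nabla\phi\le0$, and $\phi\ge\frac12$ on $(s,s+\tau')\times Q'$ for some $\tau'>0$ independent of $s$. By Step 4 we may take $G(x)=x^j$ in \eqref{tr}, for any $j\ge1$. By H\"older's inequality, $y_j=(\int\phi\vr\hat\vr^{\,j})^{1/j}$ satisfies
\[
y_j'\le y_j\big(f(t)-cy_j^\gamma\big),
\]
where $f\in L^1$ and $c>0$ do not depend on $j$. Thus $y_j(t)\lesssim(t-s)^{-1/\gamma}$, whatever the value of $y_j(s)$. Letting $j\to\infty$ and varying $s$, we conclude that $\vr\in L^\infty L^\infty(Q')$.

Now \eqref{lame} gives $\vu\in L^2W^{1,6}_{\rm loc}$, and we may take $\tau_1=1/(4K_0)$. Only finitely many iterations of Step 4 enter the size of $f$, so all bounds depend on the solution only through $L$ and $\tau_0$.
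\end{proof}

For an open set $Q'\Subset Q$ we define the amplitude
\[
\mathfrak n(t)=\norm{\nabla\vu(t)}_2+\norm{p(t)}_2+\norm{\vB(t)}_\infty+\norm{(\vr,\vu)(t)}_{L^\infty(Q')}\in[0,\infty].
\]

\begin{Theorem}[{\bf Structure of weak solutions}]\label{T1}
Assume \eqref{range}, and let $(\vr,\vu,\vB)$ be any finite energy weak solution of \eqref{pde}, \eqref{bc}.
\begin{itemize}
\item[$i)$] If $d=3$, then $\mathcal H^{\frac23+\frac1\gamma}(\Sigma)=0$. If in addition $\vB\equiv0$, then $\mathcal H^{\frac12+\frac3{2\gamma}}(\Sigma)=0$. If $d=2$, then $\dim_H\Sigma\le1/\gamma$. In all cases $\Sigma$ has Lebesgue measure zero and carries the energy defect $\fd$.
\item[$ii)$] There is a function $\epsilon(M)$, depending only on $Q,Q',p,L,T$ and tending to zero as $M\to\infty$, such that
\[
|\{t\in(0,T):\mathfrak n(t)>M\}|\le\epsilon(M).
\]
\end{itemize}
\end{Theorem}

\begin{proof}
Extend $D$ by zero to negative times. Since $\frac n2(\sigma-1)=\theta-1$ and $\sigma>\theta$, condition \eqref{H} follows from
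\begin{equation}\label{H2}
\int_{t_0-\tau}^{t_0}D\dt\le\tfrac12\delta\tau^\sigma\qquad(0<\tau\le\tau_0).
\end{equation}
For an integrable $D$ and $0<s<1$, we have $\tau^{-s}\int_{t-\tau}^tD\to0$ as $\tau\to0$ for $\mathcal H^s$-a.a.\ $t$, see \cite[Section 2.4.3]{EG}. Theorem \ref{Tcrit} thus gives $\mathcal H^\sigma(\Sigma)=0$. If $\vB\equiv0$, the same argument applied directly to \eqref{H} gives $\mathcal H^\theta(\Sigma)=0$. We take $n=3$, or let $n\searrow2$, to obtain $i)$.

For $ii)$ consider
\[
\mathfrak s_i(t)=\sum_{j\ge i}2^{j\sigma}\int_{t-2^{-j}}^tD,\qquad\int_0^T\mathfrak s_i\dt\lesssim2^{-i(1-\sigma)} .
\]
Let $i$ be large. If $t_0>2^{-i}$ and $\mathfrak s_i(t_0)\le\delta/4$, then \eqref{H2} holds with $\tau_0=2^{-i}$. The remaining times have measure $\lesssim2^{-i(1-\sigma)}$. The good times are covered by at most $1+T/\tau_1$ of the intervals $J$ of Theorem \ref{Tcrit}. On each of them, $\norm{\mathfrak n}_{L^2(J)}\le c(i,Q')$. Hence
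\[
|\{\mathfrak n>M\}|\le c\,2^{-i(1-\sigma)}+c(i,Q',T)M^{-2},
\]
and it remains to minimize over $i$.
\end{proof}

\section{Solutions with random data}\label{R}

A \emph{random weak solution} is a measurable map $(\vr,\vu,\vB)$ from a complete probability space to $L^1((0,T)\times Q)\times L^2(0,T;W^{1,2}(Q;\R^6))$ whose values are a.s.\ finite energy weak solutions. The initial state and the parameters $\mu,\lambda,\zeta,\vg,\vB_B$ may all be random. As in \cite{FLSY}, we consider deterministically bounded data, so that \eqref{L} holds a.s.\ with a deterministic $L$. If the data admit several solutions, any measurable selection is allowed. We write
\[
U=(\vr,\vm,\vB),\qquad X=L^\gamma\times L^{\frac{2\gamma}{\gamma+1}}\times L^2(Q;\R^7).
\]

\begin{Theorem}[{\bf Singular times are statistically negligible}]\label{T2}
Assume \eqref{range}, and let $(\vr,\vu,\vB)$ be a random weak solution.
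\begin{itemize}
\item[$i)$] There is a deterministic set $\Sigma_0\subset(0,T)$ such that every $t\in(0,T)\setminus\Sigma_0$ is a.s.\ regular. It satisfies $\dim_H\Sigma_0\le\frac1\gamma$ if $d=2$, and $\dim_H\Sigma_0\le\frac23+\frac1\gamma$ if $d=3$. If $\mathbb E[D(t)]$ is bounded, for instance if the solution is stationary in law, then $\Sigma_0$ is empty.
\item[$ii)$] Let $(U_k,\mathfrak n_k)$, $k=1,2,\dots$, be i.i.d.\ copies of $(U,\mathfrak n)$. Then, with $\epsilon(M)$ from Theorem \ref{T1},
\[
\int_0^T\mathbb E\Big[\Big\lVert\frac1N\sum_{k=1}^NU_k(t)\,1_{\{\mathfrak n_k(t)\le M\}}-\mathbb E[U(t)]\Big\rVert_X\Big]\dt\le c\Big(TN^{-\frac{\gamma-1}{2\gamma}}+\epsilon(M)\Big).
\]
\end{itemize}
\end{Theorem}

\begin{proof}
Let $\Sigma_0$ be the set of times that are not a.s.\ regular. If $\mathbb E[\mathfrak s_0(t)]<\infty$, then a.s.\ $\mathfrak s_i(t)\to0$ as $i\to\infty$. In that case \eqref{H2} holds a.s.\ with a random $\tau_0$, and $t\notin\Sigma_0$. The function $\overline D=\mathbb E[D]$ is integrable, and $\mathbb E[\mathfrak s_0(t)]$ is finite as soon as $\int_{t-\tau}^t\overline D=O(\tau^s)$ for some $s>\sigma$. For each $s\in(\sigma,1)$ this holds $\mathcal H^s$-a.e., and it holds everywhere if $\overline D$ is bounded. Hence $\dim_H\Sigma_0\le\sigma$ for every admissible $n$, which proves $i)$.

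The space $X$ has type $\frac{2\gamma}{\gamma+1}$, and $\norm{U(t)}_X\le c$ a.s. By \cite[Proposition 9.11]{LT}, the empirical average in $ii)$ differs from $\mathbb E[U(t)1_{\{\mathfrak n(t)\le M\}}]$ by at most $cN^{-(\gamma-1)/(2\gamma)}$ in the mean. The bias is at most $c\,\mathbb P[\mathfrak n(t)>M]$. By Fubini's theorem and Theorem \ref{T1}, its integral over $(0,T)$ is at most $c\,\epsilon(M)$.
\end{proof}

\begin{Remark}
Discarding a sample for good at its blow-up time $T_{\max}$ loses the probability $\mathbb P[T_{\max}\le t]$, which is not known to be small. In Theorem \ref{T2} a sample is ignored only while its amplitude exceeds $M$. The resulting loss tends to zero, uniformly over all laws and all selections of solutions with the same bound $L$.
\end{Remark}

\end{document}
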